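# Hamiltonian stable minimal Lagrangian submanifolds in positive Kähler–Einstein manifolds

Claude

*Autonomous unpublished manuscript*

**Contents.** 1. Introduction. 2. Notations and preliminaries. 3. Legendrian submanifolds of small angle. 4. The approximate solution. 5. Estimates. 6. Proof of the main theorems. 7. Examples.

## 1 Introduction

Minimal Lagrangian submanifolds of a Kähler–Einstein manifold are plentiful locally [Br], but closed ones are hard to find. The known constructions use extra structure: an antiholomorphic isometry [Br], a group action [AO, BG, FKW, Go], a nearby example or degeneration [Le, Ru], or explicit pieces that can be glued [HK]. We know of no published existence result for an arbitrary Kähler–Einstein manifold of positive scalar curvature.

Positive curvature also raises a question of stability. Let $\kappa>0$ be the Einstein constant. Oh [Oh] showed that a closed minimal Lagrangian is Hamiltonian stable if and only if the first eigenvalue of its Laplacian satisfies $\lambda_1\ge\kappa$. It is *strictly* Hamiltonian stable if $\lambda_1>\kappa$. H. Li [Li, Theorem 1.2] proved the following. Suppose that a Lagrangian has exact mean curvature form, $\lambda_1\ge \kappa+\delta_0$, volume at most $V_0$ and $|A|\le A_0$, and that $\int|H|^2$ is small in terms of these bounds. Then its mean curvature flow converges exponentially to a minimal Lagrangian. He remarked that he knew no strictly Hamiltonian stable minimal Lagrangian in positive scalar curvature.

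In this paper we settle both questions in complex dimension at least three. A *Killing potential* is a real function $u$ with $\Delta u=-2\kappa u$. Nonzero ones exist exactly when there is a nonzero holomorphic vector field [Ma].

**Theorem 1.1.** *Let $M$ be a compact Kähler–Einstein manifold of complex dimension $n\ge3$ with Einstein constant $\kappa>0$. Then $M$ contains a sequence of closed, connected, oriented, immersed minimal Lagrangian submanifolds $L_i$ with the following properties.*

1. *The tangent planes of $L_i$ equidistribute in the bundle of oriented Lagrangian planes of $M$.*
2. *If $M$ has no nonzero holomorphic vector field, every $L_i$ is strictly Hamiltonian stable.*
3. *Otherwise every $L_i$ is Hamiltonian stable with $\lambda_1=\kappa$, and the first eigenspace consists exactly of the restrictions of Killing potentials.*

Killing potentials restrict to $\kappa$-eigenfunctions on every minimal Lagrangian, so (3) is the best possible conclusion in that case. Stability comes from a computation of the whole limiting spectrum. Let $Y$ be the unit circle bundle of the canonical bundle $K_M$, and let $\Delta_{\mathcal H}$ be its horizontal Laplacian.

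**Theorem 1.2.** *The sequence can be chosen so that, for every $j$, the $j$-th eigenvalue of $-\Delta_{L_i}$ converges to the $j$-th eigenvalue of $-\frac12\Delta_{\mathcal H}$.*

Together with Li's theorem, Theorem 1.1 gives the following.

**Corollary 1.3.** *Suppose that $M$ has no nonzero holomorphic vector field. For each $i$, the mean curvature flow of any sufficiently $C^3$-small Hamiltonian perturbation of $L_i$ exists for all time and converges exponentially to a minimal Lagrangian.*

We do not claim that the $L_i$ are embedded, and the proof does not cover $n=2$.

The proof takes place in $Y$, where we look for Legendrians whose angle $\theta$ vanishes. We first construct a Legendrian that fills $Y$ evenly and has very small angle. Its curvature is far too large for a perturbation argument. We then join its sheets by a random network of tiny Lawlor necks. The necks couple the sheets so strongly that, at large scales, the Laplacian of the glued manifold acts like $\frac12\Delta_{\mathcal H}$. This allows us to invert the linearized operator $\Delta+\kappa$, which has no maximum principle, and also to find its index.

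Several ideas come from earlier work. Cycles with prescribed distribution of tangent planes were constructed in [BI, DLY]. Correcting an error by grafting many small models goes back to Taubes [Ta], and gluing with Lawlor necks is surveyed in [Jo]. Our main estimate is modelled on the large-scale Lipschitz estimates of homogenization theory [AL] and uses the level set iteration of De Giorgi and Stampacchia. The connectivity of the network comes from Karger's sampling theorem [Ka].

Section 2 fixes notation. Section 3 constructs the Legendrian of small angle, and Section 4 inserts the necks. The linear theory is in Section 5, the theorems are proved in Section 6, and Section 7 gives examples.

## 2 Notations and preliminaries

### 2.1 The canonical circle bundle

Let $\eta$ be the multiple of the connection form on $\pi:Y\to M$ with $d\eta=\pi^*\omega$. Let $\xi$ be its Reeb field and $\mathcal H=\ker\eta\cong\pi^*TM$. On $Y$, the symbol $\nabla$ denotes covariant derivatives in horizontal directions, and $dy$ is the invariant probability measure. The tautological $n$-form $\Psi$ satisfies
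$$\iota_\xi\Psi=0,\qquad d\Psi=i\kappa\,\eta\wedge\Psi .$$
Let $G\to Y$ be the bundle of oriented Lagrangian planes in $\mathcal H$. The angle of $P\in G$ is defined by $\Psi(P)=e^{i\theta(P)}$.

A *Legendrian* will always be closed, oriented and immersed, but possibly disconnected. It projects to a Lagrangian in $M$ with $H=J\nabla\theta$, so the projection is minimal if $\theta=0$. It is *graded* if $\theta$ is lifted to a real function. For graded Legendrians we replace $G$ by the cover on which $\theta$ is real.

A function $\psi$ on $Y$ generates the contact field $V_\psi=\psi\xi+J\nabla\psi$. For an orthonormal basis $e_i$ of $P$, put
$$T_\psi(P)=\sum_i\langle(\cos\theta+J\sin\theta)\nabla_{e_i}\nabla\psi,e_i\rangle .$$
Using $H=J\nabla\theta$ and Cartan's formula, we find on any Legendrian that
$$\operatorname{div}(\cos\theta\,\nabla\psi)=T_\psi-\operatorname{div}\big(\sin\theta\,(J\nabla\psi)^\top\big),\qquad (\mathcal L_{V_\psi}\operatorname{Im}\Psi)(P)=T_\psi(P)+\kappa\psi\cos\theta. \tag{2.1}$$

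Let $h_t$ be the probability measure on $\{\theta=t\}\subset G$ that projects to $dy$ and is $SU(n)$-invariant in each fibre. Let $\mathfrak k$ be the space of Killing potentials, pulled back to $Y$, and let $\Pi$ be the $L^2$ projection onto $\mathfrak k$.

**Lemma 2.1.**

1. *As a current, $h_t$ is closed. The fibre average of $T_\psi$ with respect to $h_0$ is $\frac12\Delta_{\mathcal H}\psi$.*
2. *The only eigenfunctions of $-\frac12\Delta_{\mathcal H}$ with eigenvalue at most $\kappa$ are the constants and the elements of $\mathfrak k$.*
3. *For every Legendrian $L$ and every $u\in\mathfrak k$, we have $\int_Lu\operatorname{Im}\Psi=0$.*

*Proof.* (1) The barycentre of $h_t$ is an invariant primitive $n$-vector. So the current is dual to $\eta\wedge\operatorname{Re}(c\Psi)$ for a constant $c$, and this form is exact. The average of the orthogonal projection onto $P$ is half the identity.

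(2) Decompose functions into sections of $K_M^k$. For $k\neq0$, the Bochner–Kodaira formula gives $-\frac12\Delta_{\mathcal H}\ge n|k|\kappa/2>\kappa$. For $k=0$, use the estimate $\lambda_1(M)\ge2\kappa$ of Lichnerowicz and Matsushima.

(3) The field $V_u$ covers a holomorphic Killing field, so it multiplies $\Psi$ by an imaginary constant. The Hessian of $u$ is $J$-invariant, so $T_u=-\kappa u$ on $\{\theta=0\}$. By (2.1) the constant is zero. Hence $0=\int_L\iota_{V_u}d\operatorname{Re}\Psi=-\kappa\int_Lu\operatorname{Im}\Psi$. ∎

Let $d$ be the Carnot–Carathéodory distance on $Y$. Its balls $B(y,t)$ have volume comparable to $t^Q$, where $Q=2n+2$. Suppose that
$$\mathcal P=\tfrac12\Delta_{\mathcal H}+t-\mathcal K$$
is invertible, where $\mathcal K$ is a constant multiple of the projection onto finitely many eigenspaces. We use the standard subelliptic estimates [RS, SC] for $\mathcal P$ and its Green function $\mathcal G$:
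$$\|F\|_{H^k}+\|\nabla^2F\|_{H^k}\le C_k\|\mathcal PF\|_{H^k},\qquad |\nabla_y^i\nabla_{y'}^j\mathcal G|\le C_{ij}\,d(y,y')^{2-Q-i-j}. \tag{2.2}$$

Each unitary frame of $\mathcal H_y$ gives a chart modelled on the Heisenberg group $\mathbb H=\mathbb C^n\times\mathbb R\cong J^1\mathbb R^n$, lifted from a Darboux chart of $M$. Its Heisenberg dilation by $1/r$ is called an *$r$-chart*. On bounded sets of an $r$-chart, the metric and $\Psi$ are $O(r)$-close to the flat ones. Legendrians close to a plane are graphs of 1-jets. They can therefore be bent onto one another by cutting off their potentials, without loss of derivatives.

### 2.2 Weighted Legendrians

Throughout, $\varepsilon$ is a small parameter and $\Lambda=\log(1/\varepsilon)$.

A *weighted Legendrian* is a pair $(L,D)$ with $D>0$. Its measure $\mu_L$ on $G$ is $D^{-1}$ times the image of the volume measure under $x\mapsto T_xL$. For measures, $\|\cdot\|$ is the norm dual to $C^1$. We say that $L$ has *scale* $\rho$ if $|\nabla^jA|\le\rho^{-1-j}$ for $0\le j\le20$.

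A contactomorphism $\phi$ acts on measures by push-forward, weighted by the Jacobian along the plane, so that $\phi_*\mu_L=\mu_{\phi(L)}$. Choose finitely many functions $F_i$ whose contact fields span every tangent space of $G$. Let $\phi_v$ be the time-one flow generated by $\sum v_iF_i$. For small $\sigma$, let $\mathcal S\mu$ be the average of $(\phi_v)_*\mu$ against a smooth bump on $|v|\le\sigma$.

The map $v\mapsto\phi_v(P)$ is a submersion. This and approximation by Riemann sums give the following facts.

- **(S1)** The measure $\mathcal S\mu$ has a smooth density, with $C^k$ norm at most $C_k\sigma^{-C(k+1)}\|\mu\|_{(C^5)^*}$. Also $\|\mathcal S\mu\|\le(1+C\sigma)\|\mu\|$.
- **(S2)** If $\mu_L$ has mass at most $\varepsilon^{-C}$, then for any $K$ a weighted union $L'$ of $\varepsilon^{-O(K+C)}$ copies $\phi_v(L)$ satisfies $\|\mu_{L'}-\mathcal S\mu_L\|\le\varepsilon^K$. We call $L'$ a *spreading* of $L$. Spreading changes angles by $O(\sigma)$ and the scale by a bounded factor.
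- **(S3)** For $j\le\Lambda$, the fibre measures of $\mathcal S^jh_t$ are within $O(\Lambda\sigma)$ of those of $h_t$. Their barycentres are within $O(\Lambda\sigma)$ in every $C^k$ norm.

## 3 Legendrian submanifolds of small angle

**Proposition 3.1.** *There is a constant $C_0$ with the following property. Given $q',K>0$, there is $c>0$ such that for all small $\varepsilon$ there is a weighted Legendrian $(L,D)$ satisfying:*

1. *$L$ has scale $\varepsilon^{C_0}$, $|\theta|\le E:=\Lambda^{-q'}$, $D\ge\varepsilon^{-K}$ and $\operatorname{Vol}(L)\le e^{\Lambda^2}$.*
2. *$\|\mu_L-\bar\mu\|\le\varepsilon^K$ for a measure $\bar\mu$ whose fibre measures are all within $\varepsilon^c$ of those of $h_0$.*
3. *$|D^{-1}\int_L\psi\operatorname{Im}\Psi|\le\varepsilon^K\|\psi\|_{C^1}$ for all functions $\psi$ on $Y$.*

In this section $\sigma=\varepsilon^\vartheta$, with $\vartheta>0$ small and fixed in §3.4. Exponents denoted by $C$ do not depend on $\vartheta$, $q'$ or $K$. We may thus assume $\sigma^{-C}\le\varepsilon^{-1/100}$ for the finitely many exponents that occur. Put
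$$h=h_0+\sqrt\varepsilon\,(h_1+h_{-1}).$$
A weighted Legendrian is *controlled* if $D^{\pm1}$, its volume, and each of the finitely many derivatives of $A$ that we use are bounded by $\varepsilon^{-C}$.

### 3.1 Approximation with signs

A function on $G$ is *odd* if it changes sign with the orientation of the plane.

**Lemma 3.2.** *There is a controlled $(L,D)$ such that $|\mu_L(\varphi)-h(\varphi)|\le\varepsilon^2\|\varphi\|_{C^5}$ for all odd $\varphi$.*

*Proof.* Fix a small Legendrian sphere in $J^1\mathbb R^n$ that contains a disc of the zero section around $0$. We transplant it by charts, and we allow the disc to be replaced by the 1-jet of a compactly supported function $f$. We claim that for small $\delta$ there is a family $\mathcal F$ of $\delta^{-C}$ such spheres, with derivative bounds $\delta^{-C}$, such that
$$\|\varphi\|_{C^5}\le1\ \text{ and }\ \max_{L\in\mathcal F}\Big|\int_L\varphi\Big|\le\delta^C\quad\Longrightarrow\quad|h_t(\varphi)|\le C\delta\ \text{ for all }t. \tag{3.1}$$
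The frames of the charts are taken from a $\delta^C$-net. Below, $\chi$ is a bump function and $\delta_1$ is a high power of $\delta$.

For a unit vector $v\in P$, let $P_t$ be obtained by rotating $v$ towards $Jv$ through the angle $t$. Set $\mathcal D\varphi(P,v)=(\partial_t^2+1)\varphi(P_t)|_{t=0}$. In a chart adapted to $(P,v)$, the integral of $\varphi$ over the jet of $f$ has the form $\int\Phi(x,f,\nabla f,\nabla^2f)\,dx$. The second derivative of $\Phi$ at the origin in the variable $f_{11}$ is $\mathcal D\varphi(P,v)$. For
$$f=\delta_1^9\,\chi(x/\delta_1)\cos(x_1/\delta_1^4),$$
Taylor's formula shows that the integral changes by $c\,\delta_1^{n+2}(\mathcal D\varphi+O(\delta_1))$. So the hypothesis of (3.1) gives $|\mathcal D\varphi|\le C\delta_1$.

On each fibre of $G$ the operator $\mathcal D$ has injective symbol, so its kernel is finite dimensional. We show that the kernel consists of restrictions of $n$-forms. Extend $\varphi$ homogeneously with degree one to the cone of simple Lagrangian $n$-vectors. Then $\mathcal D\varphi=0$ says that $\varphi$ is linear on each 2-plane $\{e_1\wedge\dots\wedge e_{n-1}\wedge v\}$ in the cone. The kernel is therefore a representation of $Sp(2n,\mathbb R)$. On each irreducible summand, evaluation at $e=e_1\wedge\dots\wedge e_n$ is a highest weight vector of the dual, with the same weight as $e$. So the summand is dual to the primitive $n$-vectors and consists of linear functions.

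Let $\varphi_0$ be the fibrewise projection of $\varphi$ onto the kernel. The elliptic estimate and interpolation give $|\varphi-\varphi_0|\le C\delta_1^c$. Wedging with $\omega$ is an isomorphism $\Lambda^{n-1}\mathcal H^*\to\Lambda^{n+1}\mathcal H^*$. As in [Rum], we can therefore extend $\varphi_0$ to an $n$-form on $Y$ with $d\varphi_0=\eta\wedge\psi$. For $f=\delta^5\chi(x/\delta)$, the integral of $\varphi_0$ changes by $c\,\delta^{n+5}(\psi(P)+O(\delta))$. Hence $|\psi(P)|\le C\delta$ on $G$.

The Reeb flow rotates $h_t$ at speed $\kappa$, and $h_t$ is closed. So $\kappa\,\partial_th_t(\varphi_0)=h_t(\psi)=O(\delta)$. Since $h_{t+\pi}(\varphi_0)=-h_t(\varphi_0)$, this proves (3.1).

By (3.1) and homogeneity,
$$|h(\varphi)|\le\tfrac12\varepsilon^2\|\varphi\|_{C^5}+\varepsilon^{-C}\max_{\mathcal F}\Big|\int_L\varphi\Big|.$$
The Hahn–Banach theorem gives real coefficients, of total size at most $\varepsilon^{-C}$, with which the members of $\mathcal F$ approximate $h$ within $\frac12\varepsilon^2$. Round them to multiples of $1/D$, and reverse the orientation where they are negative. ∎

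### 3.2 Cancellation and grading

**Lemma 3.3.** *There is a controlled graded $(L,D)$ with $|\theta|\le7/2$ and $\|\mu_L-\mathcal Sh\|\le\varepsilon$.*

*Proof.* Let $m$ be the density of $\mathcal S\mu_L$ for the Legendrian of Lemma 3.2. The support of $\mathcal Sh$ is disjoint from its image under reversal of orientation. By (S1), the function $(m(P)-m(-P))_+$ is therefore within $O(\varepsilon^{3/2})$ of the density of $\mathcal Sh$. Replace $L$ by a spreading, of scale $\rho_1=\varepsilon^C$. We will cancel oppositely oriented sheets.

Let $\tau$ be a high power of $\varepsilon$ and let $r=\tau^2\rho_1$. The precision of the spreading can be chosen after $r$. Divide $L$ into the Voronoi cells of a $\tau\rho_1$-net. In normal coordinates on each cell, take the cubes of a grid of side $r$ that lie in the cell. They cover all but a fraction $O(\tau)$ of $L$.

A cube determines a unitary frame at its centre, and a sign that compares the frame with the orientation of $L$. Take $\varepsilon^{-C}$ copies of $L$, with the position of the grid running through a fine net of rigid motions. Then the frames of sign $\pm$ are distributed with density $m(\pm P)$. The error is one of relative mass $O(\tau)$, plus one that is smaller than any prescribed power of $\varepsilon$ in $\|\cdot\|$.

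Partition the unitary frame bundle into cubical cells of diameter $\tau r^2$. In each cell, pair as many cubes of opposite sign as possible. The measure of the unpaired cubes is within $O(\varepsilon^{3/2})$ of $\mathcal Sh$.

In an $r$-chart, two paired cubes are $O(\tau)$-close to the unit cube of the zero section. Let $\tau'$ be a small power of $\tau$. Take a smooth convex domain of volume $1-O(\tau')$ at distance at least $3\tau'$ from the boundary of the unit cube, and let $\varrho$ be the distance to it. Bend both sheets onto the zero section over $\{\varrho\le2\tau'\}$, and delete the domain from both. Over $\{0\le\varrho\le\tau'\}$, replace them by the fronts
$$z=\pm\sqrt{\tau'}\,\varrho^{3/2}\chi(\varrho/\tau').$$
These meet along a cusp edge. The result is a smooth Legendrian, and it is oriented because the signs were opposite. It is controlled, and its measure is within $O(\varepsilon^{3/2})$ of $\mathcal Sh$ if $\tau$ is small enough.

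It remains to grade it. We use Yomdin's theorem [Yo]: for a function with bounded $C^{2n}$ norm on the unit ball of $\mathbb R^n$, the image of $\{|\nabla f|\le\delta\}$ has measure $O(\sqrt\delta)$. It gives $c$ with $|c-\pi|<1/10$ such that $|\nabla\theta|\ge\varepsilon^C$ on the hypersurface $W=\{\theta=c\}$.

Choose an immersed plane curve that agrees with the horizontal axis outside a compact set, turns through $-2\pi$, and has $\int p\,dq=0$. We can keep its tangent angle in $[-2\pi-\frac1{20},\frac1{20}]$. In a Weinstein neighbourhood of a collar $W\times(-\delta,\delta)$, replace the second factor by a copy of this curve, scaled down by a high power of $\varepsilon$.

The new angle is the old one plus the tangent angle of the curve, up to a small error. It has a real lift, which lies in $(c-2\pi,c)$ outside the collar and in $[-7/2,7/2]$ everywhere. The modified region has negligible volume. ∎

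### 3.3 Decreasing the angle

**Lemma 3.4.** *Let $(L,D)$ be graded, of scale $\rho_1\ge\varepsilon^C$, with $|\theta|\le4$ and $\theta\le t$. Let $j<\Lambda$ and $\delta\ge\varepsilon$. Assume one of the following:*

- *$p=1$, $2\le t\le4$ and $\|\mu_L-\mathcal S^jh\|\le\delta\le\varepsilon^{9/10}$;*
- *$p=0$, $E/2\le t\le3$ and $\|\mu_L-\mathcal S^jh_0\|\le\delta\le\varepsilon^{2/5}$.*

*Then there is a graded weighted Legendrian of scale $E^3\rho_1$ and volume at most $\varepsilon^{-C}\operatorname{Vol}(L)$ with*
$$\min(\min\nolimits_L\theta,\,p)-CE^2\le\theta\le t-c\,(t-p).$$
*Its measure is within $C\delta/E$ of $\mathcal S^{j+1}h$, respectively $\mathcal S^{j+1}h_0$. The symmetric statement holds for the minimum of $\theta$.*

*Proof.* We begin with a model neck. Fix a smooth even function $k$ with $k(u)=|u|$ for $|u|\ge1$ and $k''>0$ on $(-1,1)$. For $0<\alpha\le3$, set
$$\gamma(u)=e^{i(p+\alpha/2)}\big(u\cos\tfrac\alpha2+ik(u)\sin\tfrac\alpha2\big),\qquad\mathcal N=\{\gamma(u)^{1/n}x:\ u\in\mathbb R,\ x\in S^{n-1}\}.$$
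This is a simply connected Lagrangian of scale $c\alpha^{1/n}$. Its angle $\arg\gamma'(u)$ increases from $p$ to $p+\alpha$. Outside the unit ball, its Legendrian lift consists of a *lower plane* of angle $p$ and an *upper plane* of angle $p+\alpha$.

For $\delta_0>0$, the angle is at most $p+\alpha-c(\delta_0)\alpha$ where $u\le1-\delta_0$. The part $u\ge1-3\delta_0$ is a graph over the upper plane, and the Hessian of its potential is $o(1)\alpha$ as $\delta_0\to0$.

Replace $L$ by a fine spreading, and put $a=t-p$ and $r=E^2\rho_1$. Choose a maximal $10r$-separated set $\{x_i\}$ in $\{\theta\ge t-a/4\}$, for the intrinsic distance. In an $r$-chart at $x_i$, place the model with $\alpha=\theta(x_i)-p$ so that its upper plane is tangent to $L$. A *partner* of $x_i$ is a point of $L$ whose position and graded tangent plane, in this chart, are within $E^2$ of those at the centre of the lower plane.

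By (S1) and (S3), the partners of $x_i$ have mass at least $\sqrt\varepsilon\,E^Cr^Q$ if $p=1$, and at least $E^Cr^Q$ if $p=0$. The comparison measure gives no mass to $\{\theta\ge t-a/2\}$. By (S1), the $r$-discs around the points $x_{i'}\in B(x_i,Cr)$ therefore have total mass $O(\delta\sigma^{-C}r^Q)$, which is much smaller. So we can choose partners one after another, keeping them $10r$-separated in $L$.

Bend the two sheets onto the two planes and insert the necks. In the $r$-charts the bending is $O(E^2)$, so it changes angles by $O(E^2)$.

The angle has now decreased near the $x_i$. To decrease it on all of $\{\theta\ge t-a/4\}$, take a radial function $\psi$ supported in $|x|\le11$, with $\Delta\psi\ge0$ for $|x|\ge\frac12$ and $\Delta\psi\ge1$ for $\frac12\le|x|\le\frac{21}2$. Let $\zeta$ be a cutoff that vanishes on the part $u\le1-3\delta_0$ of each neck. It equals one on the part $u\ge1-2\delta_0$ and away from the necks. On the upper sheets, add the potential $-c_1a\,\zeta\sum_i\psi(x-x_i)$, working in the $r$-charts. The supports have bounded overlap.

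Choose first $\delta_0$ and then $c_1$ small. There are three cases, up to errors $O(E^2)$.

- Where $\zeta=1$ within distance $10r$ of some $x_i$, the angle drops by at least $c_1a/2$.
- Where $\zeta<1$, it was already at most $t-c(\delta_0)a$, and it changes by at most $C(\delta_0)c_1a$.
- At all other points it was at most $t-a/4$, and it changes by $O(c_1a)$.

This gives the bounds on $\theta$. All modifications involve mass at most $C\mu_L\{\theta\ge t-a/2\}\le C\delta/E$. ∎

### 3.4 Proof of Proposition 3.1

Start from Lemma 3.3. A bounded number of applications of Lemma 3.4, with $p=\pm1$, gives $|\theta|\le5/2$. From then on we compare with $h_0$, at the cost of an error $O(\sqrt\varepsilon)$. After $O(\log\Lambda)$ further applications with $p=0$, we have $|\theta|\le\frac34E$.

The error in the measure and the inverse of the scale grow in total by a factor $e^{O(\log^2\Lambda)}$. So the hypotheses of the lemma persist. We obtain $L$ with scale $\varepsilon^{C}$ and volume $e^{O(\Lambda\log\Lambda)}$, and with $\|\mu_L-\mathcal S^jh_0\|\le\varepsilon^{2/5}$.

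To obtain (3), let $\Xi(y)\in\Lambda^n\mathcal H_y$ be the barycentre of $\mathcal S\mu_L$, and let $\Xi_0$ be that of $h_0$. By (S1) and (S3),
$$\|\Xi-\Xi_0\|_{H^k}\le\sqrt\sigma\qquad\text{for }k\le c/\vartheta .$$
Put $m=\operatorname{Im}\Psi(\Xi)$. By Lemma 2.1(3), $\Pi m=0$.

By (2.1), the operator $P_\Xi F=(\mathcal L_{V_F}\operatorname{Im}\Psi)(\Xi)$ is linear in $F$ and $\nabla^2F$, and $P_{\Xi_0}=\frac12\Delta_{\mathcal H}+\kappa$. By Lemma 2.1(2), (2.2) and a Neumann series, we can solve $(P_\Xi-\Pi)F=-m$ with $\|F\|_{H^k}\le C\|m\|_{H^k}$. Move the measure by the time-one flow of $V_F$. The new function $m'$ equals $\Pi F+O(\|m\|_{H^k}^2)$ in $H^{k-k_1}$, where $k_1$ depends only on $n$. Since $\Pi m'=0$, we get
$$\|m'\|_{H^{k-k_1}}\le C\|m\|^2_{H^k}.$$

After $O(\log(K/\vartheta))$ such steps we have $|m|\le\varepsilon^{K+1}$. These steps use $O(\log(K/\vartheta))$ derivatives, which are available once $\vartheta$ is small. Their composition $\phi$ is $O(\sqrt\sigma)$-close to the identity in $C^{30}$. Take $\bar\mu=\phi_*\mathcal S\mu_L$, and apply $\phi$ to a sufficiently fine spreading of $L$. Taking more copies makes $D\ge\varepsilon^{-K}$. ∎

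## 4 The approximate solution

Put $b=\Lambda^{-q}$, with $q$ large. From now on, $u\lesssim v$ means $u\le C\Lambda^Cv$, with an exponent independent of $q$. Thus any fixed positive power of $b$ absorbs the implied constants. Let $\beta=b^{1/1000}$ and $r=\varepsilon^{C_0+1}$, and set
$$\rho=b^{1/n}r,\quad r_1=b^{1/(4n)}r,\quad R=b^{-1/20}r,\quad\ell=b^{-1/2}\rho,\quad s_1=\beta^{-4}\ell,\quad s=\beta^{-5}\ell .$$
Since $n\ge3$, we have $R/\ell\le b^{1/10}$. So $\rho\ll r_1\ll r\ll R\ll\ell\ll s_1\ll s$.

Take $L$ from Proposition 3.1, with $q'/q$ and $K$ large. In an $r$-chart, on the ball of radius $b^{-1}$, each sheet of $L$ is then as close as any prescribed power of $b$ to an affine plane of angle zero. Its measure is equally close to a multiple of the invariant measure on $\mathbb H\times SU(n)/SO(n)$. So integrals over boundedly many sheets, of functions with Lipschitz constant $b^{-C}$, can be computed in this *flat model* with error $O(b^{10})$. We call such errors *negligible*.

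### 4.1 Choice of the necks

We recall the Lawlor necks [La, IJO, Jo]. Let $\phi_1,\dots,\phi_n>0$ have sum $\pi$. There is an exact special Lagrangian asymptotic to $\mathbb R^n\cup\operatorname{diag}(e^{i\phi_k})\mathbb R^n$, depending smoothly on the angles. Its Legendrian lift is asymptotic to two planes whose heights differ by a nonzero gap of fixed sign.

Dilate it so that the gap has absolute value comparable to $\rho^2$. Outside a ball of radius $C_1\rho$, each end is the jet of a function
$$u=c\,|x|^{2-n}+O(\rho^{n+1}|x|^{1-n}),\qquad|c|\le C\rho^n, \tag{4.1}$$
with the corresponding bounds on derivatives. The coefficients $c$ of the two ends are opposite.

Fix a nonzero smooth function $\chi_*$ of the angles and of $\mathrm{gap}/\rho^2$, with values in $[0,1]$. We take its support compact, with distinct angles and with the sign of the gap as above. A *candidate* is a Reeb chord of $L$ for which $\chi_*>0$, where the angles are those between the tangent planes at its ends.

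In the flat model, the $\chi_*$-weighted number of ends per unit volume of a sheet is a constant multiple of $D\rho^2$. Choose $p_*\le1$ so that this density times $p_*$ is $r^{-n}$. By $SU(n)$-invariance, the two kinds of ends have the same distribution of $|c|$ on every sheet. So the mean density of $c$ is zero, up to a negligible error.

Take a maximal $R$-separated subset of $L$, with its Voronoi cells. Two cells are *adjacent* if their centres are within intrinsic distance $4R$. For a function $g$ that is constant on cells, write $|\delta g|$ for the jump across an adjacency or a chord, and set
$$S(g)=R^n\sum_{\rm adjacent}|\delta g|,\qquad C(g)=r^n\sum_{\rm candidates}p_*\chi_*|\delta g|,$$
$$J_t(g)=\int_L\operatorname*{avg}_{x'\in L\cap B(x,t)}|g(x)-g(x')|\,dx .$$

**Lemma 4.1.** *For $R\le t\le20s$, we have $J_t(g)\lesssim(t/R)S(g)+C(g)$.*

*Proof.* Call a kernel $\Gamma\ge0$ on $L\times L$ *admissible* if its marginals are bounded and $\iint\Gamma\,|g(x)-g(x')|\lesssim(t/R)S(g)+C(g)$. Bounded sums and compositions of admissible kernels are admissible. So are kernels dominated by admissible ones.

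Spread each candidate, with weight $r^np_*\chi_*$, smoothly over the product of the $\rho$-discs around its ends, and symmetrize. The resulting kernel $\Gamma_0$ is admissible. In a $\rho$-chart, up to a negligible error, $D\rho^Q\Gamma_0$ is a fixed Lipschitz function of the two pointed tangent planes. This function is symmetric, nonzero and invariant under $\mathbb H\rtimes SU(n)$.

The pairs where it is positive generate an equivalence relation with open classes on the connected space $\mathbb H\times SU(n)/SO(n)$. So a finite sum of its iterates is bounded below on any compact set of pairs. Computing the iterates in the flat model, we see that the kernel $\Gamma_1$ of smooth averaging over $L\cap B(x,\rho)$ is admissible.

The kernel $\Gamma_2$ of averaging over intrinsic balls of radius $t$ is admissible, by chaining adjacent cells. In the flat model, $\Gamma_1\Gamma_2\Gamma_1\Gamma_2\Gamma_1$ describes two independent horizontal steps $v_1,v_2$, together with perturbations of size $\rho\ll t$. Each step has density bounded below on $|v|\le t$. The map
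$$(v_1,v_2)\mapsto(v_1+v_2,\tfrac12\omega(v_1,v_2))$$
is a submersion at $v_2=-v_1\ne0$. Hence this kernel is at least $c(Dt^Q)^{-1}$ when $d(x,x')\le ct$. A bounded number of further compositions reaches distance $t$. ∎

Now *choose* each candidate independently with probability $p_*\chi_*$. *Discard* a chosen chord if one of its ends is within intrinsic distance $r_1$ of an end of another chosen chord, and *keep* the rest. Denote the ends of the kept chords by $x_j$, and their coefficients in (4.1) by $c_j$. Fix a cutoff $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. Let $B_0=\Delta(\chi(|x|)|x|^{2-n})$ for $x\neq0$, with $B_0(0)=0$.

**Lemma 4.2.** *With positive probability, all of the following hold.*

1. *Every intrinsic $r$-ball contains at most $\Lambda^3$ chosen ends.*
2. *Every intrinsic $R$-ball contains $\lesssim b^{3/20}(R/r)^n$ discarded ends.*
3. *For every $x\in L$, we have $\big|R^{-n}\sum_jc_jB_0((x-x_j)/R)\big|\lesssim b^{1+3/40}$.*
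4. *For every $g$ constant on cells, $C(g)\lesssim S(g)+r^n\sum_{\rm kept}|\delta g|$.*

*Proof.* It suffices to check (1)–(3) on a net of at most $e^{2\Lambda^2}$ points. We show that each check fails with probability at most $e^{-c\Lambda^3}$. For (1), this is Chernoff's bound.

For (2), consider the close pairs of chosen chords that have an end in the ball. Their expected number is $O(b^{1/4}(R/r)^n)$. If $e$ is this expectation, the probability that $k$ disjoint pairs occur is at most $e^k/k!$ [ET]. So a maximal disjoint family has $\lesssim1+b^{1/4}(R/r)^n$ members. By (1), each member accounts for $\lesssim1$ discarded ends. Since $(r/R)^n\le b^{3/20}$, this gives (2).

For (3), the sum over all chosen ends has negligible mean and standard deviation $O(b(r/R)^{n/2})$. Apply Bernstein's inequality, and then (2).

For (4), we use Karger's theorem [Ka, Theorem 2.1]. It states that if a graph on $V$ vertices has independent edge weights in $[0,1]$, and every cut has expected weight at least $C\log V$, then with probability $1-O(1/V)$ every cut has at least half its expected weight. Take the cells as vertices. Join adjacent cells by $\lceil(R/r)^n\rceil$ edges of weight one, and add the random edges given by the candidates.

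A cut with indicator function $g$ has expected weight comparable to $r^{-n}(S(g)+C(g))$. This is $\gtrsim(R/r)^n$ if the cut separates adjacent cells. Otherwise $g$ is constant on the components of $L$. Since $Y$ is connected, $g$ then takes different values at two points within distance $R$. One of the $R$-discs around these points gives $J_{4R}(g)\ge cR^n$, and Lemma 4.1 gives the same lower bound for the cut.

Since $\log V\le2\Lambda^2$, Karger's theorem applies. By the coarea formula,
$$C(g)\lesssim S(g)+r^n\sum_{\rm chosen}|\delta g|\qquad\text{for all }g .$$
For each discarded chord, compare the values of $g$ at both ends with its values on $L\cap B(x,R)$, where $x$ is one of the ends. By (2), the discarded chords contribute $\lesssim b^{3/20}J_{5R}(g)$. Lemma 4.1 lets us absorb this term. ∎

### 4.2 Gluing

Fix such a choice. Let $d_j$ be the intrinsic distance to $x_j$, and let $L^\circ$ be the complement of the balls $\{d_j<C_1\rho\}$. Each kept chord determines a Lawlor neck, up to a negligible change of the two planes. Let $u_j$ be the potential of its end at $x_j$, in normal coordinates. On $L^\circ$, set
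$$U=\sum_j\chi(d_j/R)\,u_j,$$
with one modification. Near $x_i$, the sum of the terms with $j\ne i$ is cut off between $d_i=4C_1\rho$ and $d_i=3C_1\rho$.

Let $\Sigma$ be the jet of $U$ in a Weinstein neighbourhood of $L$, with the cores of the necks inserted. On the overlaps the two descriptions differ negligibly, and we interpolate between them. Define
$$w=\min(r,\min_jd_j)\ \text{ on }L^\circ,\qquad w=\rho\ \text{ on the cores},\qquad\nu=(r/w)^n .$$
Then $b\le b\nu\le1$. Summing (4.1) with the help of Lemma 4.2(1) gives
$$|U|\lesssim b\nu w^2+bR^2,\qquad|\nabla U|\lesssim b\nu w+bR,\qquad|\nabla^kU|\lesssim b\nu w^{2-k}\quad(k\ge2). \tag{4.2}$$
So $\Sigma$ has bounded geometry at scale $w$, up to powers of $\Lambda$. The mean of $\nu$ on any intrinsic $R$-ball is $\lesssim1$.

Let $\chi_\ell$ be a smooth bump at scale $\ell$ in $Y$, and let $\Phi\in C^1(G)$. By (4.2) and Proposition 3.1(2),
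$$\Big|D^{-1}\int_\Sigma\chi_\ell\Phi-h_0(\chi_\ell\Phi)\Big|\lesssim b\,\ell^Q\|\Phi\|_{C^1}. \tag{4.3}$$

Write $|e|_w$ for the scale-invariant $C^{0,1/2}$ norm on the intrinsic ball of radius $w/10$ around a point. For functions $e,f$ on $\Sigma$ and $\psi$ on $Y$, define
$$|\psi|_\sharp=\int_Y\sup_{B(y,\ell)}\big(|\psi|+|\nabla\psi|+\ell|\nabla^2\psi|\big)\,dy,$$
$$\|e\|_*=\sup_\Sigma\frac{|e|_w}{b\nu}+\sup_\psi\frac{|\int_\Sigma e\psi|}{D\,b\ell\,|\psi|_\sharp},\qquad\|f\|_{**}=\sup_\Sigma\Big(\frac{|f|}{b\ell}+\frac{|\nabla f|}{w\sqrt{b\nu}}+\frac{|\nabla^2f|_w}{b\nu}\Big).$$

**Lemma 4.3.** *The angle of $\Sigma$ satisfies $\|\sin\theta\|_*\lesssim b^{1/20}=\beta^{50}$.*

*Proof.* On the cores, $\theta$ is negligible. At a point within $r_1/2$ of an end $x_i$, write $U=u_i+V$. At other points, put $V=U$. Before the cutoff near $x_i$, we have $|\nabla^2V|\lesssim(\rho/r_1)^n=b^{3/4}$, and $|V|+\rho|\nabla V|\lesssim b^{1/5}\rho^2$ near $x_i$. So this cutoff contributes $\lesssim b^{1/5}$, in a region where $b\nu$ is comparable to one.

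Elsewhere, each $u_j$ solves the special Lagrangian equation, so
$$\theta=R^{-n}\sum_jc_jB_0((x-x_j)/R)+\text{terms}\lesssim b^{3/4}\,b\nu+b\rho/R .$$
Lemma 4.2(3) bounds the sum. Its derivative at scale $w$ is $\lesssim bw/R\le b^{1+1/20}$. This bounds the first part of the norm.

For the second part, $\Sigma-L$ bounds a chain. It consists of the jets of $tU$ for $0\le t\le1$, and of a cone inside a ball of radius $C\rho$ for each neck. We have
$$d(\psi\operatorname{Im}\Psi)=d\psi\wedge\operatorname{Im}\Psi+\kappa\psi\,\eta\wedge\operatorname{Re}\Psi,\qquad|\xi\psi|\le C|\nabla^2\psi| .$$
The jets contribute at most $C\int\big(|\nabla\psi||\nabla U|+(|\psi|+|\nabla^2\psi|)|U|\big)$. Each cone contributes at most $C\sup\big(\rho^{n+1}|\nabla\psi|+\rho^{n+2}(|\psi|+|\nabla^2\psi|)\big)$. By (4.2), the total is $\lesssim DbR|\psi|_\sharp\le b^{1/10}Db\ell|\psi|_\sharp$. The integral over $L$ is smaller still, by Proposition 3.1(3) with $K$ large. ∎

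## 5 Estimates

Let $\mathcal P=\frac12\Delta_{\mathcal H}+t-\mathcal K$ be invertible, as in (2.2). Write $\mathcal Kf=k_0\sum_a\varphi_a\int_Yf\varphi_a$ with $\varphi_a$ orthonormal. On $\Sigma$, define the symmetric operator
$$\mathcal Lf=\operatorname{div}(\cos\theta\,\nabla f)+t\cos\theta\,f-\mathcal K_\Sigma f,\qquad\mathcal K_\Sigma f=k_0D^{-1}\sum_a\varphi_a\int_\Sigma f\varphi_a .$$

**Theorem 5.1.** *For small $\varepsilon$, the operator $\mathcal L$ is invertible and $\|f\|_{**}\lesssim\beta^{-11}\|\mathcal Lf\|_*$. This holds uniformly for $t$ in any compact set on which $\mathcal P$ is invertible.*

In this section, averages over balls of $Y$ are taken over their intersections with $\Sigma$.

### 5.1 A Poincaré inequality

**Lemma 5.2.** *For $\ell\le t'\le10s$ and every Lipschitz function $g$ on $\Sigma$,*
$$\int_\Sigma\nu(x)\operatorname*{avg}_{x'\in B(x,t')}|g(x)-g(x')|\,dx\lesssim t'\int_\Sigma\sqrt\nu\,|\nabla g| .$$

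*Proof.* Put $\mathcal E=\int_\Sigma\sqrt\nu|\nabla g|$. Extend $g$ from $L^\circ$ across the holes by a bounded $W^{1,1}$ extension at scale $\rho$. On each cell, let $\hat g$ be the mean of $g$ over the intrinsic $3R$-ball around the centre. The Euclidean Poincaré inequality gives $S(\hat g)\lesssim R\mathcal E$.

On a dyadic annulus around $x_j$, the mean of $|g-\hat g(x_j)|$ is at most $C\int|\nabla g|\max(d_j,\rho)^{1-n}$, where the integral is over the $3R$-ball. The same bound holds on the core, after adding $C\rho^{1-n}\int_{\rm core}|\nabla g|$. Each such annulus or core has $\nu$-measure $O(r^n)$, and there are $\lesssim1$ of them for each $j$. By Lemma 4.2(1),
$$\sum_{d_j\le4R}r^n\max(d_j,\rho)^{1-n}\lesssim R+r^nw^{1-n}\lesssim\ell\sqrt\nu .$$
Summing over $j$, we get
$$\int_\Sigma\nu|g-\hat g|+r^n\sum_{\rm kept}|\delta\hat g|\lesssim\ell\,\mathcal E .$$
Lemmas 4.2(4) and 4.1 now give $J_{2t'}(\hat g)\lesssim t'\mathcal E$. The claim follows, because $\Sigma$ is within distance $C\rho$ of $L$ and $\nu$ has mean $\lesssim1$ on each cell. ∎

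### 5.2 The zero order estimate

**Lemma 5.3.** *If $\mathcal Lf=e$ and $\|e\|_*\le1$, then*
$$N:=\sup|f|+s_1^{-1}\sup_{d(x,x')\le s_1}|f(x)-f(x')|\le\beta^{-7}b\ell .$$

*Proof.* Suppose not. Then $b\ell\le\beta^7N$.

*Step 1: energy.* Let $t_1\in\{s_1,s\}$, and let $O$ be the oscillation of $f$ on $B(y,Ct_1)$. Test the equation with $\zeta^2(f-c)$, where $\zeta$ is a cutoff at scale $t_1$ and $c$ is a value of $f$ on the ball. The mean of $|e|$ is $\lesssim b$, so
$$\Big(\operatorname*{avg}_{B(y,4t_1)}|\nabla f|^2\Big)^{1/2}\lesssim O/t_1+bt_1+t_1N. \tag{5.1}$$
Applying Lemma 5.2 to a cutoff times $f-c$ gives, for $\ell\le t'\le t_1$,
$$\operatorname*{avg}_{x\in B(y,t_1)}\ \operatorname*{avg}_{x'\in B(x,t')}|f(x)-f(x')|\lesssim t'\,(O/t_1+bt_1+t_1N). \tag{5.2}$$
For $t_1=s_1$, the right-hand sides are $\lesssim N$ and $\lesssim t'N$.

*Step 2: the smoothed function.* Let $k(y,x)\ge0$ be a smoothing kernel on $Y$ at scale $s_1$, with $\int_Yk(y,x)\,dx=1$. Put
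$$F(y)=\int_\Sigma k(y,\cdot)f\Big/\int_\Sigma k(y,\cdot).$$
We claim that
$$|F|+|\nabla F|+s_1|\nabla^2F|\lesssim\beta^4N. \tag{5.3}$$
Fix $y$. It suffices to bound $D^{-1}\int_\Sigma k'(f-c)$ in two cases:

- $k'=k(y,\cdot)$ and $c=0$;
- $k'=s_1^{j-1}\nabla_y^jk(y,\cdot)$ for $j=1,2$, and $c=F(y)$. Here $\int_Yk'=0$.

Let $\psi=\mathcal P^{-1}k'$ and $\varrho=s_1+d(y,\cdot)$. By (2.2), in both cases,
$$|\nabla^i\psi|\lesssim\varrho^{1-Q-i},\qquad|f-c|\,|\nabla^i\psi|\lesssim N\varrho^{2-Q-i}\qquad(i\le3).$$
In the second case we used $|f-c|\lesssim N\varrho$. Note that $\int_Y\varrho^{-Q}\lesssim1$ and $\int_Y\varrho^{-Q-1}\lesssim1/s_1$.

Put $W=T_\psi-\frac12\Delta_{\mathcal H}\psi+t(\cos\theta-1)\psi$. By (2.1) and the symmetry of $\mathcal L$, with all integrals over $\Sigma$,
$$\int k'(f-c)=\int e\psi-c\int\psi\,\mathcal L1-\int(f-c)(\mathcal K-\mathcal K_\Sigma)\psi-\int\sin\theta\,\langle\nabla f,J\nabla\psi\rangle-\int(f-c)W .$$
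We divide by $D$ and estimate the five terms.

The first is $\lesssim b\ell|\psi|_\sharp\lesssim\beta^7N$. In the second, $c\int_Y\psi\,\mathcal P1=c\int_Yk'=0$. So the second and third terms measure only the difference between integration over $\Sigma$ and over $Y$. By (4.3), they are $\lesssim bN$. The mean of $\theta^2$ on $s_1$-balls is $\lesssim b$, so (5.1) bounds the fourth term by $\lesssim\sqrt b\,N$.

For the fifth term, take a partition of unity $\chi_i$ at scale $\ell$. Let $f_i$ be the mean of $f$ on the support of $\chi_i$. By Lemma 2.1(1) and (4.3),
$$\Big|D^{-1}\int\chi_iW\Big|\lesssim\ell^Q\sup_{\operatorname{supp}\chi_i}\big(b|\psi|+b|\nabla^2\psi|+\ell|\nabla^3\psi|\big).$$
So the terms $(f_i-c)\int\chi_iW$ contribute $\lesssim(b+\ell/s_1)N$. By (5.2) with $t'$ comparable to $\ell$, the terms $\int\chi_i(f-f_i)W$ contribute $\lesssim\ell N\int_Y\varrho^{-Q-1}\lesssim(\ell/s_1)N$. Since $\ell/s_1=\beta^4$, this proves (5.3).

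*Step 3: the remainder is small on average.* Put $u=f-F$ on $\Sigma$. Then $|u|\le s_1N$. By (5.3), the oscillation of $f$ on balls of radius $Cs$ is therefore $\lesssim s_1N$. Now (5.2), with $t_1=s$ and $t'=s_1$, gives
$$\operatorname*{avg}_{B(y,s)}|u|\lesssim\beta s_1N\qquad\text{for all }y. \tag{5.4}$$

*Step 4: the remainder is small everywhere.* Put $\Theta=\beta s_1N/s^2$. By (2.1) and (5.3),
$$\operatorname{div}(\cos\theta\,\nabla u)=e'+\operatorname{div}Z,\qquad|e'|\lesssim\nu\Theta,\qquad|Z|=|\sin\theta\,(J\nabla F)^\top|\lesssim\sqrt\nu\,s\Theta .$$
By (5.4), there is $k_*\lesssim s^2\Theta$ such that, for $k\ge k_*$, the function $g=(u-k)_+$ vanishes on at least half of $\Sigma\cap B(y,s)$ for every $y$. Lemma 5.2 then gives $\int\nu g\lesssim s\int\sqrt\nu|\nabla g|$.

Let $a(k)=\int_{\{u>k\}}\nu$. Testing the equation with $g$ gives
$$\int|\nabla g|^2\lesssim s\Theta\int\sqrt\nu|\nabla g|\le s\Theta\,a(k)^{1/2}\Big(\int|\nabla g|^2\Big)^{1/2}.$$
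Hence $\int\nu g\lesssim s^2\Theta\,a(k)$. So raising $k$ by an amount $\lesssim s^2\Theta$ halves $a(k)$.

Initially $a(k)\lesssim e^{\Lambda^2}$. After $\Lambda^3$ halvings we reach a level $k\lesssim s^2\Theta$ with $a(k)\le\rho^n$, and so $\int g\lesssim\rho^ns^2\Theta$. Apply the local maximum principle on intrinsic balls of radius comparable to $w$. Since $w^2\nu\le\ell^2$, it gives $u\lesssim s^2\Theta$. The same holds for $-u$.

Thus $|u|\lesssim\beta s_1N$. Together with (5.3) this gives $N\lesssim\beta N$, a contradiction. ∎

### 5.3 Higher order estimates

*Proof of Theorem 5.1.* Let $\|\mathcal Lf\|_*\le1$ and put $\Theta=\beta^{-11}$. By Lemma 5.3, we have $|f|\le\Theta b\ell$. Since $b\ell^2=\rho^2$, the oscillation of $f$ on balls of radius $C\ell$ is $\lesssim\Theta\rho^2$. Schauder estimates at scale $w$ give
$$w|\nabla f|+w^2|\nabla^2f|_w\lesssim\Theta\rho^2. \tag{5.5}$$
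This is the required bound where $w\le C\rho$.

Elsewhere, work in normal coordinates on an intrinsic $\ell$-ball of $L$. Let $\tilde f$ be $f$ minus one of its values there, cut off at scale $\rho$ around the holes. By (4.2), the coefficients of $\operatorname{div}(\cos\theta\,\nabla\cdot)$ differ from the flat ones by $\lesssim b\nu$ in scale-invariant norms. So (5.5) gives $|\Delta_{\mathbb R^n}\tilde f|_w\lesssim\Theta b\nu$.

Write $\tilde f$ as a Newtonian potential plus a harmonic function. By Lemma 4.2(1), on this ball,
$$\int\frac{b\nu(x')\,dx'}{|x-x'|^{n-1}}\lesssim b\nu w+b\ell,\qquad\int_{|x-x'|>w/10}\frac{b\nu(x')\,dx'}{|x-x'|^n}\lesssim b\nu .$$
The potential is $\lesssim\Theta b\ell^2$, so the harmonic part is $\lesssim\Theta\rho^2$. On the concentric ball of half the radius we obtain
$$|\nabla f|\lesssim\Theta(b\nu w+b\ell),\qquad|\nabla^2f|_w\lesssim\Theta b\nu .$$
Since $b\ell=\sqrt b\,\rho\le w\sqrt{b\nu}$, this is the stated estimate. It shows that $\mathcal L$ is injective. As $\mathcal L$ has index zero, it is invertible. ∎

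## 6 Proof of the main theorems

### 6.1 Existence

The usual construction of a Weinstein neighbourhood, by the normal exponential map and Moser's radial homotopy, is local along $\Sigma$. It therefore gives a neighbourhood of radius $\gtrsim w$ with scale-invariant bounds. Its lift to $Y$ has
$$\eta=dz-\lambda,\qquad\Psi=e^{i\kappa z}\Psi_0,\qquad d\Psi_0=-i\kappa\,\lambda\wedge\Psi_0,$$
where $\lambda$ is the Liouville form and $\Psi_0$ is an $n$-form on a neighbourhood of the zero section of $T^*\Sigma$.

For small $\|f\|_{**}$, let $\Sigma_f$ be the jet of $f$. Let $\mathcal M(f)$ be the density of $\operatorname{Im}\Psi|_{\Sigma_f}$ with respect to the volume of $\Sigma$. Then
$$\mathcal M(f)=\sin\theta+\operatorname{div}(\cos\theta\,\nabla f)+\kappa\cos\theta\,f+\mathcal Q(f).$$

**Lemma 6.1.** *For $\|f\|_{**},\|f'\|_{**}\le\beta$,*
$$\|\mathcal Q(f)-\mathcal Q(f')\|_*\lesssim(\|f\|_{**}+\|f'\|_{**})\,\|f-f'\|_{**}.$$

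*Proof.* The remainder $\mathcal Q$ is a smooth function of $(f,\nabla f/w,\nabla^2f)$ that vanishes to second order. Each of these variables is $\lesssim\sqrt{b\nu}\,\|f\|_{**}$. This bounds the first part of the norm.

For the second part, the homotopy formula and the equation for $d\Psi_0$ give
$$(df)^*\Psi_0=\Psi|_\Sigma+d\alpha_f+O(|\nabla f|^2),\qquad\alpha_f=\int_0^1(t\,df)^*\iota_{df}\Psi_0\,dt .$$
The part of $\alpha_f$ that is linear in $f$ is $i\,\iota_{\nabla f}\Psi$. Multiplying by $e^{i\kappa f}$, we find $\mathcal Q(f)=\operatorname{div}Z+\mathcal Q_0$, with
$$|Z|\lesssim|\nabla f|\big(|f|+|\nabla f|/w+|\nabla^2f|\big)\lesssim w\,b\nu\,\|f\|_{**}^2,\qquad|\mathcal Q_0|\lesssim|f|^2+|\nabla f|^2 .$$
The local means of both are $\lesssim b\ell\|f\|_{**}^2$. Integrating by parts against $\psi$ bounds the second part of the norm. The same computation applies to differences. ∎

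Take $t=\kappa$ and $\mathcal K=\Pi$. Then $\mathcal P$ is invertible by Lemma 2.1(2). The equation $\mathcal M(f)=\Pi_\Sigma f$ reads
$$f=-\mathcal L^{-1}\big(\sin\theta+\mathcal Q(f)\big).$$
By Lemma 4.3, Theorem 5.1 and Lemma 6.1, the right-hand side is a contraction of the ball $\|f\|_{**}\le\beta^{38}$. Let $f$ be its fixed point. It is smooth by elliptic regularity.

We have $\mathcal M(f)=u|_\Sigma$ for some $u\in\mathfrak k$. The space $\mathfrak k$ is finite dimensional, and the displacement from $\Sigma$ to $\Sigma_f$ tends to zero. So Lemma 2.1(3) and (4.3) give
$$0=\int_{\Sigma_f}u\operatorname{Im}\Psi=(1+o(1))\,D\,\|u\|^2_{L^2(Y)}.$$
Hence $u=0$, and the angle of $\Sigma_f$ vanishes. Its projection to $M$ is a closed minimal Lagrangian.

As $\varepsilon\to0$, the tangent planes and metrics of $\Sigma_f$ and $\Sigma$ become uniformly close. By (4.3), $\mu_{\Sigma_f}\to h_0$. The measure $h_0$ projects to the invariant probability measure on the oriented Lagrangian planes of $M$. Letting $\varepsilon$ run through a sequence tending to zero defines the $L_i$ and proves Theorem 1.1(1).

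### 6.2 The spectrum

*Proof of Theorem 1.2.* Let $0=\lambda_0^\infty<\lambda^\infty_1\le\cdots$ be the eigenvalues of $-\frac12\Delta_{\mathcal H}$. For a fixed function $\psi$ on $Y$, equidistribution gives
$$D^{-1}\int_{\Sigma_f}\psi^2\to\int_Y\psi^2,\qquad D^{-1}\int_{\Sigma_f}|(\nabla\psi)^\top|^2\to\frac12\int_Y|\nabla\psi|^2 .$$
By the min-max principle, $\limsup_i\lambda_j(L_i)\le\lambda_j^\infty$.

For the reverse inequality, let $T>0$ not be an eigenvalue, and let $m$ be the number of eigenvalues below $T$. Take $\mathcal K$ to be $T+1$ times the projection onto the corresponding eigenfunctions. Then $\mathcal P$ is negative definite for all $t\in[0,T]$. By Theorem 5.1, the operator $\mathcal L$ is invertible for all these $t$ once $\varepsilon$ is small.

At $t=0$ the operator $\mathcal L$ is nonpositive, hence negative definite. By continuity it is negative definite at $t=T$. So on a subspace of codimension at most $m$,
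$$\int_\Sigma\cos\theta\,|\nabla g|^2\ge T\int_\Sigma\cos\theta\,g^2 .$$
Now $\cos\theta\to1$ uniformly, and the metrics of $\Sigma$ and $\Sigma_f$ differ by a factor $1+o(1)$. Hence $\liminf_i\lambda_m(L_i)\ge T$. This proves the theorem. ∎

*End of the proof of Theorem 1.1.* For large $i$ we have $\lambda_1(L_i)>0$, so $L_i$ is connected. By Lemma 2.1(2) and Theorem 1.2, there is $c>0$ such that, for large $i$, exactly $1+\dim\mathfrak k$ eigenvalues of $L_i$ lie below $\kappa+c$.

The constants account for one of them. By (2.1), each $u\in\mathfrak k$ satisfies $\Delta_{L_i}u=-\kappa u$. By equidistribution, restriction to $L_i$ is injective on $\mathfrak k$ for large $i$. So these functions account for all the others. Discarding finitely many terms proves (2) and (3). ∎

*Proof of Corollary 1.3.* A $C^3$-small Hamiltonian perturbation of $L_i$ has exact mean curvature form and small $\int|H|^2$. Its volume and second fundamental form are bounded, and its first eigenvalue stays above $\kappa+c/2$. So Li's theorem applies. ∎

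## 7 Examples

**Example 1.** Let $M=\mathbb{CP}^n$ with $n\ge3$ and $\kappa=2(n+1)$, so that $Y=S^{2n+1}/\mathbb Z_{n+1}$. The Hamiltonian stable minimal Lagrangians in $\mathbb{CP}^n$ known to us from the literature are homogeneous [Oh, AO, BG]. Theorem 1.1 gives infinitely many noncongruent ones, each with $\lambda_1=2(n+1)$ of multiplicity exactly $n^2+2n$. None has a continuous symmetry, because the potential of a Killing field tangent to $L_i$ would vanish on $L_i$. Their eigenvalues converge to the numbers
$$2pq+n(p+q),\qquad p,q\ge0,\quad p\equiv q\pmod{n+1}.$$

**Example 2.** Every smooth cubic threefold carries a Kähler–Einstein metric [LX] and has no nonzero holomorphic vector field. It therefore contains infinitely many strictly Hamiltonian stable minimal Lagrangians, and Corollary 1.3 applies to each of them. No real structure or other symmetry is needed.

**Example 3.** For $M$ as in Theorem 1.1, the cone over $Y$ is Calabi–Yau after the usual rescaling, and the cones over the Legendrians $\Sigma_f$ are special Lagrangian. So this cone contains special Lagrangian cones with smooth immersed links that equidistribute in $Y$.
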